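\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}[1]{\textbf{\boldmath #1}}

\title[Polluted Bootstrap Percolation]{Polluted Bootstrap Percolation\\ with Any Threshold Below the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bootstrap percolation; random environment; multiscale analysis}
\subjclass[2020]{60K35; 82B43}

\begin{document}

\begin{abstract}
Let each vertex of $\Z^d$ be initially occupied with probability $p$ or permanently closed with probability $q$, and let any other vertex become occupied once $r$ of its neighbors are. We prove a conjecture of Morris in full: whenever $d>r$, the final occupied density tends to $1$ as $(p,q)\to(0,0)$ in any manner. Gravner and Holroyd proved this for $r=2$. We also show that the critical density of closed vertices, in the limit $p\to0$, is $1-\Theta(r/d)$ uniformly in $d$ and $r$, and we find the sharp constant in the iterated exponential that governs the occupation time of the origin. For $d=r$ we deduce that the critical scaling is $q=p^{d+o(1)}$.
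\end{abstract}

\maketitle

\section{Introduction}

Bootstrap percolation describes a growing set that needs several points of contact in order to advance. We determine when such growth can overcome a small fixed density of immovable defects, however rare its starting points may be.

Fix integers $d\ge r\ge1$ and parameters $p>0$ and $q\ge0$ with $p+q\le1$. The \df{sites} of $\Z^d$ are independently \df{closed} with probability $q$, \df{initially occupied} with probability $p$, and empty otherwise. A site that is not closed is \df{open}. Closed and occupied sites never change. Under the \df{standard} rule with \df{threshold} $r$, at each time step every empty site with at least $r$ occupied nearest neighbors becomes occupied. Under the \df{modified} rule it must have occupied neighbors in at least $r$ of the $d$ coordinate directions. The \df{final density} $\phi(p,q)$ is the probability that the origin is occupied at some time.

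This model is due to Gravner and McDonald \cite{GM}, who found that for the standard rule with $d=r=2$ the final density drops from near $1$ to near $0$ when $q$ is of order $p^2$. Morris \cite[Conjecture 4.6]{Mor} predicted that for $d>r$ a small fixed $q$ cannot prevent an infinite occupied cluster, whatever the value of $p$. Gravner and Holroyd \cite{GH} proved this for $r=2$, showing that $\phi\to1$ as $(p,q)\to(0,0)$, and asked for which other pairs $(d,r)$ the same is true. Our main result covers all of them.

\begin{thm}\label{main}
Let $d>r\ge1$, and consider either rule. There exist $q_0>0$ and $C$, depending only on $d$, such that the following hold for all $q\le q_0$ and all $p>0$.
\begin{enumerate}[\rm(i)]
\item We have $1-q-Cq^{2(d-r+1)}\le\phi(p,q)\le1-q$. In particular, $\phi\to1$ as $(p,q)\to(0,0)$.
\item Almost surely, the set of sites that are never occupied has only finite connected components.
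\item With probability at least $1-Cq$, the eventually occupied set has an infinite component containing the origin.
\end{enumerate}
\end{thm}

The hypothesis $d>r$ cannot be weakened \cite[Section 1]{GH}. For the modified rule the exponent in (i) is exact, since an empty site stays empty if both its neighbors are closed in each of $d-r+1$ directions.

Following \cite{GH}, put $\phi^+(q)=\lim_{p\to0}\phi(p,q)$ and $q_c(d,r)=\inf\{q:\phi^+(q)=0\}$. Theorem~\ref{main} gives $q_c>0$. Problem (iv) of \cite{GH} asks whether $q_c\to1$ as $d\to\infty$, and how fast. We find the order of $1-q_c$ throughout the range $d>r$.

\begin{thm}\label{high}
There are absolute constants $c,C>0$ such that, for either rule and all $d>r\ge1$,
\[
c\,r/d\le 1-q_c(d,r)\le C\,r/d .
\]
\end{thm}

Problem (v) of \cite{GH} concerns the time $T$ at which the origin becomes occupied. Let $\beta(u)$ be the positive root of
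\begin{equation}\label{beta}
\beta^2=\bigl(1-(1-u)^{r-1}\bigr)\beta+u(1-u)^{r-1},
\end{equation}
and let
\[
g(x)=-\log\beta(1-e^{-x}),\qquad \lambda=\lambda(d,r)=\int_0^\infty g(x^{d-r+1})\,dx .
\]
This is the sharp threshold constant of the unpolluted model \cite{BBM,BBDM}. We show that it is unaffected by pollution, even when $q$ is far larger than $p$. Write $\exp^{(k)}$ for the $k$-fold iterated exponential.

\begin{thm}\label{time}
Consider the standard rule with $d>r\ge2$, and let $\epsilon>0$. With probability tending to $1$ as $(p,q)\to(0,0)$,
\[
\exp^{(r-1)}\Bigl(\frac{\lambda-\epsilon}{p^{1/(d-r+1)}}\Bigr)\le T\le
\exp^{(r-1)}\Bigl(\frac{\lambda+\epsilon}{p^{1/(d-r+1)}}\Bigr).
\]
\end{thm}

Finally, let $d=r$. Ding, Yang and Zhuang \cite[Theorem 1.4]{DYZ} proved that $\phi\to0$ if $p\to0$ and $q\ge Cp^d$, for a suitable $C=C(d)$. A bound in the other direction with the same power was known for $d=2$ \cite{GM} and $d=3$ \cite{GHS}. As anticipated in \cite{DYZ}, Theorem~\ref{main} supplies one in every dimension, by the block argument of \cite{GHS}. Thus the critical exponent sought in Problem (ii) of \cite{GH} is $d$.

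\begin{cor}\label{diag}
Let $d=r\ge2$, and consider either rule. If $p\to0$ and $q=o\bigl((p/\log p^{-1})^d\bigr)$, then $\phi(p,q)\to1$.
\end{cor}

\subsection*{Background}

With no closed sites and $d\ge r$, every $p>0$ leads to complete occupation \cite{vE,Sch}. The scale on which this happens was identified with increasing precision in a series of works including \cite{AL,Hol,BBM,BBDM}; see \cite{Mor} for a survey. For the polluted model, in addition to the papers above, we mention the logarithmic correction found in \cite{GHLS} for the modified rule in the plane.

The cases $3\le r<d$ of Morris's conjecture are listed as open in \cite[Section 1.2]{DYZ}. A footnote there reports that Gravner, Hartarsky, Holroyd, Sivakoff and Szab\'o are preparing a paper that proves the conjecture and determines the exponent for $d=r$. We have not seen that work, and claim no priority over it for these two statements. The report does not mention the questions answered by Theorems~\ref{high} and~\ref{time}.

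Our proof does not use the oriented surfaces of \cite{GH}. It draws on two older ideas. One is Schonmann's induction \cite{Sch}, in which a new layer on a face of an occupied box is viewed as a model with dimension and threshold both reduced by one. The other is the stability of eroders, discovered by Toom \cite{Too} and proved in a hierarchical way by G\'acs and Reif \cite{GR}. Our decomposition of the closed sites into levels is of the kind used in \cite{GR,DRS}, and Proposition~\ref{escape} is a deterministic stability statement in this tradition. Related methods have been used to show that bootstrap growth is blocked \cite{BBMS,HS,DYZ}. The estimate \eqref{nogap} in the proof of Theorem~\ref{time} comes from \cite{Hol,BBM}.

\subsection*{Outline of proof and organization}

A box that has been filled as far as possible still has holes around the closed sites. These holes are obstacles for the next layer, which is therefore left with larger holes. Schonmann's induction can succeed only if this loss does not accumulate.

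To prevent it, we work with a deterministic class of obstacle sets, called \emph{sparse}, that is preserved by thickening and by restriction to hyperplanes (Section~\ref{s-sparse}). Section~\ref{s-repair} contains the only essential use of $d>r$. There we show that if no hole in the final state of a box crosses that box, then all holes lie in a fixed thickening of the obstacles. Hence, after each layer is added, the holes shrink back to their former size. The induction is carried out in Section~\ref{s-growth}, and Theorem~\ref{main} and Corollary~\ref{diag} follow in Section~\ref{s-final}.

In Section~\ref{s-high} we derive Theorem~\ref{high} from Theorem~\ref{main}, applied with both dimension and threshold close to $d/2$. Section~\ref{s-time} refines the induction to prove Theorem~\ref{time}. Some questions that remain are collected in Section~\ref{s-open}.

\subsection*{Notation and conventions}

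Distances and diameters refer to the supremum norm $\|\cdot\|$, unless we specify $\|\cdot\|_1$. Paths and connectivity refer to the nearest-neighbor graph. The coordinate vectors are $e_1,\dots,e_d$, and $y\ge x$ means that $y_i\ge x_i$ for all $i$. A \df{box} is a product of finite integer intervals. It is an \df{$n$-box} if each of them has between $n$ and $3n$ elements. An example is $Q_n=[-n,n]^d\cap\Z^d$ for $n\ge1$.

We generate the initial state from the closed set and an independent set $A$ of \df{seeds}, which contains each site independently with probability $p/(1-q)\ge p$. The initially occupied sites are the open seeds. Everything occupied by the modified rule is also occupied by the standard rule.

\section{Sparse sets}\label{s-sparse}

Let $M\ge40^5$ be an integer, to be chosen later, and define scales by $\ell_0=1$ and $\ell_{k+1}=M^{k+1}\ell_k$. Then
\[
\sum_{k\ge0}\frac{\ell_k}{\ell_{k+1}}\le\frac2M,\qquad \sum_{j\le k}\ell_j\le2\ell_k,\qquad \ell_k=M^{k(k+1)/2}\le M^{2^k}.
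\]

A \df{graded set} is a set $X\subseteq\Z^d$ with a given decomposition $X=\bigcup_{k\ge0}X_k$ into \df{levels}, which may overlap. Subsets of $X$ inherit its grading. For a positive integer $b$, the \df{thickening} $X^b$ is the graded set with levels
\[
X^b_k=\{x:\dist(x,X_k)\le b\ell_k\}.
\]
Note that $(X^b)^{b'}=X^{b+b'}$.

\begin{defn}
For an integer $a\ge2$, a graded set $X$ is \df{$a$-sparse} if, for each $k$, the distance between any two sites of $X_k$ is either at most $a\ell_k$ or at least $\ell_{k+1}/a$.
\end{defn}

The condition becomes weaker as $a$ increases, and it passes to subsets. It imposes no relation between different levels.

\begin{lemma}\label{basic}
Let $X$ be $a$-sparse, where $a\le M^{1/5}$.
\begin{enumerate}[\rm(i)]
\item If $a\le b\le M^{1/5}$, then $X^b$ is $3b$-sparse.
\item Every connected subset of $X_0\cup\dots\cup X_h$ has diameter at most $2a\ell_h$.
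\item If $X_k=\emptyset$ for $k>h$, then $X$ contains at most a fraction $4a^2/M+4a\ell_h/n$ of any axis-parallel segment of at least $n$ sites.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Two sites of $X_k^b$ are at distance at most $(a+2b)\ell_k$ or at least $\ell_{k+1}/a-2b\ell_k\ge\ell_{k+1}/(2a)$.

(ii) We use induction on $h$. Put $\Delta=2a\ell_{h-1}$, or $\Delta=0$ if $h=0$, so that $2\Delta+2\le a\ell_h$. Consider a finite path in $X_0\cup\dots\cup X_h$. Each portion that avoids $X_h$ has diameter at most $\Delta$, so we may assume that the path visits $X_h$. Successive visits are at distance at most $\Delta+2$. Since $a\ell_h+\Delta+2<\ell_{h+1}/a$, sparsity forces each visit in turn to be within $a\ell_h$ of the first. The ends of the path are therefore at distance at most $a\ell_h+2\Delta+2\le2a\ell_h$.

(iii) A segment of $n'\ge n$ sites can be cut into at most $an'/\ell_{k+1}+1$ pieces of diameter less than $\ell_{k+1}/a$. Each contains at most $a\ell_k+1\le2a\ell_k$ sites of $X_k$. Now sum over $k\le h$.
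\end{proof}

\begin{lemma}\label{random}
If $q\le M^{-8d}/4$, then almost surely the closed set has a $4$-sparse grading $X$, determined by that set, with
\[
\P(x\in X_k)\le(M^{5d}q)^{2^k}\qquad\text{for all $x$ and $k$.}
\]
\end{lemma}

\begin{proof}
Let $Y_0$ be the closed set. Let $Y_{k+1}$ consist of those $x\in Y_k$ for which some $y\in Y_k$ satisfies $4\ell_k<\|x-y\|\le\ell_{k+1}$. Whether $x\in Y_k$ depends only on sites within distance $\ell_1+\dots+\ell_k\le2\ell_k$ of $x$. So $\pi_k=\P(x\in Y_k)$ satisfies $\pi_{k+1}\le(3\ell_{k+1})^d\pi_k^2$. As $\sum_{j\ge1}j(j+1)2^{-j-1}=4$, we get
\[
\pi_k^{2^{-k}}\le q\prod_{j\ge1}(3\ell_j)^{d2^{-j}}=(3M^4)^dq\le M^{5d}q .
\]
In particular $\bigcap_kY_k$ is almost surely empty. Take $X_k=Y_k\setminus Y_{k+1}$.
\end{proof}

\section{Repair}\label{s-repair}

When $d>r$, an open site that is never occupied has at least two coordinate directions in which neither neighbor is ever occupied. The next result shows that a finite set with this kind of property must stay near the obstacles.

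\begin{prop}\label{escape}
Let $d\ge2$ and $40d\le a\le M^{1/5}$, and let $X$ be $a$-sparse. Let $W$ be a finite set such that every $x\in W\setminus X$ satisfies $x+e_i\in W$ for at least two values of $i$. Then $W\subseteq X^{2a}$.
\end{prop}

Away from $X$ we can walk upward in $W$ while keeping any one coordinate fixed. This lets us pass an obstacle, by fixing a coordinate in which we are already separated from it. We need a version of this at every scale. Put
\[
N=6da,\qquad \epsilon_k=10aN\sum_{j<k}\frac{\ell_j}{\ell_{j+1}},\qquad W_k=W\setminus\bigcup_{j<k}X_j^{2a},
\]
and note that $2N\epsilon_k\le1440\,d^2a^3/M\le1$. A \df{$k$-step sparing $i$} from $x$ leads to a site $y\in W_k$ with
\[
y\ge x,\qquad \ell_k\le\|y-x\|_1\le2\ell_k,\qquad y_i-x_i\le\epsilon_k\|y-x\|_1 .
\]
Call $x$ \df{$k$-free} if $x\in W_k$ and $\dist(x,X_j)>3\ell_k$ for all $j\ge k$.

\begin{lemma}\label{step}
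In the setting of Proposition~\ref{escape}, for each $k$-free site $x$ and each $i$ there is a $k$-step sparing $i$ from $x$.
\end{lemma}

\begin{proof}
A $0$-free site lies in $W\setminus X$, so the case $k=0$ holds by hypothesis. Assume the claim for $k$, and let $x$ be $(k+1)$-free. Starting at $x$, we make a sequence of \emph{moves}. Each consists of at most $N+1$ $k$-steps, and starts and ends in $W_{k+1}$. We stop when a move ends at a site $y$ with $\|y-x\|_1\ge\ell_{k+1}$.

Every site visited is within $\ell^1$-distance $\ell_{k+1}+2(N+1)\ell_k\le2\ell_{k+1}$ of $x$. Its distance from $X_j$ for $j>k$ thus exceeds $\ell_{k+1}$. So a visited site is $k$-free provided its distance from $X_k$ exceeds $3\ell_k$, and in particular if it lies in $W_{k+1}$.

A move from $u\in W_{k+1}$ begins with a $k$-step sparing $i$, to a site $v$. If $v\in W_{k+1}$, the move ends there. Otherwise some $z\in X_k$ has $\|v-z\|\le2a\ell_k$. Since $\|u-z\|>2a\ell_k$, there is a $j$ with $|v_j-z_j|>(2a-2)\ell_k$. We then make a \emph{detour} from $v$, consisting of $N$ $k$-steps sparing $j$.

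To see that this is possible, call the sites of $X_k$ within $a\ell_k$ of $z$ \emph{near}, and the others \emph{far}. Because $2N\epsilon_k\le1$, each site $w$ reached in the detour, including $v$, has
\[
|w_j-z_j|>(2a-3)\ell_k,\qquad \|w-z\|\le(2a+2N)\ell_k .
\]
Its distance from the near sites exceeds $(a-3)\ell_k\ge3\ell_k$. Its distance from the far sites is at least $\ell_{k+1}/a-(2a+2N)\ell_k>2a\ell_k$. So $w$ is $k$-free, and the detour can be continued.

During the detour some coordinate increases by at least $N\ell_k/d=6a\ell_k$. It then exceeds the same coordinate of $z$ by at least $4a\ell_k$. The last site of the detour, and every later site, is therefore at distance at least $3a\ell_k$ from the near sites. It follows that the move ends in $W_{k+1}$, and that any later detour is caused by a far site.

Consequently, the starting points of distinct detours are at distance at least $\ell_{k+1}/a-4a\ell_k\ge\ell_{k+1}/(2a)$. They lie on an increasing sequence of total $\ell^1$-length at most $2\ell_{k+1}$, so there are at most $4a+1\le5a$ detours. All steps outside the detours spare $i$. Hence
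\[
y_i-x_i\le\epsilon_k\|y-x\|_1+5a\cdot2N\ell_k\le\epsilon_{k+1}\|y-x\|_1,
\]
and we have made a $(k+1)$-step sparing $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{escape}]
A site of $W\setminus X^{2a}$ would be $k$-free for every $k$. By Lemma~\ref{step}, $W$ would then be unbounded.
\end{proof}

Given a box $B$, a set $X$ of obstacles and a set $A$ of seeds, run the modified rule with threshold $r$, with $X\cup B^c$ closed and $(A\cap B)\setminus X$ initially occupied. Let $U_r(B,X)$ be the set of sites of $B$ that are never occupied. We allow $r=0$, in which case $U_0(B,X)=B\cap X$.

\begin{lemma}\label{repair}
Let $d>r\ge1$ and $40d\le a\le M^{1/5}$, and let $X$ be $a$-sparse. If no component of $U_r(B,X)$ meets two opposite faces of $B$, then $U_r(B,X)\subseteq X^{2a}$.
\end{lemma}

\begin{proof}
Let $W$ be a component. After reflecting some coordinates, we may assume that $x+e_i\in B$ for all $x\in W$ and all $i$. A site $x\in W\setminus X$ has eventually occupied neighbors in at most $r-1\le d-2$ directions. For each of the remaining directions $i$ we have $x+e_i\in W$. So Proposition~\ref{escape} applies.
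\end{proof}

\section{Growth}\label{s-growth}

Fix an integer $K\ge1000$. In this section $X$ is a deterministic $a$-sparse set, the seeds are independent with density at least $p$, and the parameters $(d,r,a)$ satisfy
\begin{equation}\label{param}
d>r\ge0,\qquad a\ge40d,\qquad K^{r+1}a\le M^{1/5}.
\end{equation}
If $r\ge1$, then $(d-1,r-1,9a)$ satisfies \eqref{param} too.

\begin{defn}
A box $B$ is \df{filled} if $U_r(B,X)\subseteq X^{2a}$. The set $X$ is \df{$n$-small} if $X_k=\emptyset$ whenever $K^{r+1}a\ell_k>n$. A site is \df{safe} if it lies outside $X^b$, where $b=30K^ra$.
\end{defn}

Being filled is an increasing event in the seeds. By Lemma~\ref{basic}(i) and (iii), if $X$ is $n$-small then the fraction of unsafe sites in any segment of at least $n$ sites is at most
\begin{equation}\label{safe}
\frac{4(3b)^2}M+\frac{12b}{K^{r+1}a}\le\frac{400}K .
\end{equation}
In particular, at least half the sites of any $n$-box are then safe.

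\begin{prop}\label{growth}
There is $\gamma=\gamma(d,r)\in(0,1]$ with the following property. For every $p>0$ there is $L$ such that, for every $n\ge1$, every $n$-box $R$ and every $n$-small $X$,
\begin{equation}\label{scale}
\P(R\text{\rm\ is filled})\ge
\begin{cases}
L^{-1/\gamma}&\text{in all cases},\\
1-\exp(-n^\gamma)&\text{if }n\ge L.
\end{cases}
\end{equation}
\end{prop}

We begin with the deterministic part of the argument, assuming $r\ge1$. A \df{layer} on a box $B$ is a set $F=(B+e)\setminus B$, where $e=\pm e_i$. We regard $F$ as a box in a copy of $\Z^{d-1}$, and give it the obstacle set $X^{3a}\cap F$, which is $9a$-sparse. When applied to a layer, the words filled, small and safe refer to this obstacle set and to the parameters $(d-1,r-1,9a)$.

\begin{lemma}\label{extend}
Let $F$ be a layer on $B$ such that $B'=B\cup F$ is a $\tau$-box, and suppose that
\begin{equation}\label{local}
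X_k^{21a}\cap B'=\emptyset\quad\text{whenever}\quad 9K^ra\ell_k>\tau .
\end{equation}
Then the obstacle set of $F$ is $\tau$-small. If $B$ and $F$ are filled, then so is $B'$.
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, consider the dynamics on $B'$. All of $B\setminus X^{2a}$ becomes occupied, since $B$ is filled. Each site of $F\setminus X^{3a}$ is outside $X$ and has its neighbor in $B$ outside $X^{2a}$. It therefore needs only $r-1$ further directions, which can be found within $F$. By induction on time, every site occupied by the dynamics of the layer is eventually occupied in $B'$. As $F$ is filled, the remaining sites of $F$ lie in $(X^{3a})^{18a}$. Thus
\[
U_r(B',X)\subseteq X^{21a}\cap B'.
\]
The set on the right is $63a$-sparse. If it is nonempty, let $h$ be its highest nonempty level. By Lemma~\ref{basic}(ii) and \eqref{local}, its components have diameter at most $126a\ell_h<\tau-1$. None of them meets two opposite faces of $B'$, and Lemma~\ref{repair} gives $U_r(B',X)\subseteq X^{2a}$.
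\end{proof}

Let $z$ be a safe site of an $n$-box $R$, and put $R_t(z)=R\cap(z+Q_t)$. Then $R_0(z)=\{z\}$ and $R_{3n}(z)=R$. At \df{stage} $t\in[1,3n]$ we pass from $R_{t-1}(z)$ to $R_t(z)$ by adding at most $2d$ layers, one at a time in a fixed order. We call these the \df{layers of $z$}.

\begin{lemma}\label{droplet}
Every layer of $z$ at stage $t$ is a $\tau$-box with $\tau$-small obstacle set, where $\tau=\min(t,n)\ge t/3$. If $R_{t-1}(z)$ and the layers at stage $t$ are filled, then so is $R_t(z)$.
\end{lemma}

\begin{proof}
A box between $R_{t-1}(z)$ and $R_t(z)$ has all its sides between $\min(t,n)$ and $\min(2t+1,3n)$, so it is a $\tau$-box. If $X_k^{21a}$ meets $R_t(z)$, then $b\ell_k<t+21a\ell_k$ because $z$ is safe. This gives $27K^ra\ell_k<t\le3\tau$. So \eqref{local} holds, and Lemma~\ref{extend} applies to each layer in turn.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
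We use induction on $r$. For $r=0$ every box is filled, and we take $\gamma=L=1$. Let $r\ge1$, and suppose that \eqref{scale} holds for $(d-1,r-1,9a)$ with constants $\gamma'$ and $L'$. Increasing $L'$ if necessary, assume that $L'\ge2/p$.

Let $z\in R$ be safe. If $z$ is a seed and all its layers are filled, then every $R_t(z)$ is filled, by Lemma~\ref{droplet}. Apply the first case of \eqref{scale} to the stages $t<3L'$ and the second case to the others. By Harris's inequality, this event has probability at least
\[
p\,(L')^{-6dL'/\gamma'}\prod_{t\ge1}\bigl(1-e^{-(t/3)^{\gamma'}}\bigr)^{2d}\ge\theta:=\exp(-CL'\log L'),
\]
where $C$ is a large constant depending only on $d$ and $\gamma'$. We set
\begin{equation}\label{recur}
\gamma=\gamma'/5,\qquad L=\theta^{-4}=\exp(4CL'\log L').
\end{equation}
The first case of \eqref{scale} follows.

Now let $n\ge L$ and $w=\lceil\sqrt n\,\rceil\ge L'$. Choose a maximal family $z_1,\dots,z_J$ of safe sites of $R$ at mutual distances greater than $3w$. Then $\frac12(n/7w)^d\le J\le(3n)^d$. The events that the boxes $R_w(z_i)$ are filled are independent, and each has probability at least $\theta$. If one of them occurs, and the layers of that $z_i$ at all stages after $w$ are filled, then $R$ is filled. Each $z_i$ has at most $6dn$ layers, so
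\begin{equation}\label{boost}
\P(R\text{ is not filled})\le e^{-\theta J}+6dn(3n)^d\exp(-w^{\gamma'}).
\end{equation}
Here $\theta\ge n^{-1/4}$ and $n\ge e^{4C}$. For $C$ large enough, the right side is thus at most $\exp(-n^\gamma)$.
\end{proof}

\section{The final density}\label{s-final}

\begin{proof}[Proof of Theorem~\ref{main}]
Take
\begin{equation}\label{const}
K=1000,\qquad a=40d,\qquad M=(K^da)^5,\qquad q_0=q_0(d)=M^{-8d}/4 .
\end{equation}
Then \eqref{param} holds. Let $X$ be the closed set, graded as in Lemma~\ref{random}, and let $Z=X^{2a}$, which is $6a$-sparse. Let $U$ be the set of sites never occupied in $\Z^d$. Let $E_k$ be the event that $\dist(0,X_j)>M\ell_j$ for all $j\ge k$. Since $(2M\ell_j+1)^d\le M^{3d2^j}$,
\begin{equation}\label{Ek}
\P(E_k^c)\le\sum_{j\ge k}(M^{8d}q)^{2^j}\le2(M^{8d}q)^{2^k}.
\end{equation}
In particular, almost surely some $E_k$ occurs.

On $E_k$, the set $X\cap Q_n$ is $n$-small for all $n\ge M\ell_k$. Under either rule we have $U\cap Q_n\subseteq U_r(Q_n,X)$. Conditioning on $X$, applying Proposition~\ref{growth} and letting $n\to\infty$, we obtain
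\begin{equation}\label{UZ}
U\subseteq Z\quad\text{almost surely.}
\end{equation}

Suppose that $E_k$ occurs, and consider a finite path in $Z$ from the origin. Let $h$ be minimal such that it lies in $Z_0\cup\dots\cup Z_h$. It meets $Z_h$, and has diameter at most $12a\ell_h$ by Lemma~\ref{basic}(ii). Hence $\dist(0,X_h)\le14a\ell_h$, which forces $h<k$. So the component of the origin in $Z$, if there is one, lies in $Q_{\ell_k}$. With \eqref{UZ} and translation invariance, this proves (ii).

For (i), let $m=d-r+1$, and let $k$ be minimal with $2^k\ge2m$. Suppose that $E_k$ occurs and that the origin is open and in $U$. Its component $W$ in $U$ lies in $Q_{\ell_k}$. Let $x$ be an open site of $W$ with the largest coordinate sum. There are at least $m$ directions $i$ with both of $x\pm e_i$ in $W$, and for these $x+e_i$ must be closed. An open site with the smallest sum gives $m$ further closed sites. Therefore
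\[
0\le1-q-\phi(p,q)\le\P(E_k^c)+(|Q_{\ell_k}|\,q)^{2m}\le Cq^{2m}.
\]

For (iii), suppose that $E_0$ occurs, so that $0\notin X^{14a}=Z^{12a}$. Let $V$ be the component of the origin in $Z^c$, and let $W$ consist of $V$ and its neighbors. Then $W\setminus Z=V$. If $V$ were finite, Proposition~\ref{escape} applied to $Z$ would give $0\in Z^{12a}$. So $V$ is infinite, and it is eventually occupied by \eqref{UZ}. Now use \eqref{Ek} with $k=0$.
\end{proof}

We record for later use that, by \eqref{const}--\eqref{UZ}, there is an absolute constant $C_0$ with
\begin{equation}\label{quant}
q_0(d)\ge e^{-C_0d^2},\qquad \phi(p,q_0(d))\ge\tfrac12\quad\text{for all }p>0 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{diag}]
Tile $\Z^d$ by cubes of side $N=\lceil dp^{-1}\log p^{-1}\rceil$. Call a cube good if it has no closed site and each of its axis-parallel lines has an initially occupied site. This fails with probability at most $qN^d+dN^{d-1}e^{-pN}$, which tends to $0$.

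Suppose that a good cube has fully occupied neighbors in $d-1$ directions, say $-e_1,\dots,-e_{d-1}$. Then its lines parallel to $e_d$ become occupied one by one, in order of increasing $x_1+\dots+x_{d-1}$. Also, a cube is fully occupied initially with positive probability. So the fully occupied cubes dominate the modified model with threshold $d-1$, in which the cubes that are not good are closed. Apply Theorem~\ref{main}(i).
\end{proof}

\section{High dimensions}\label{s-high}

In this section $\rho=1-q$. Theorem~\ref{high} follows from the two propositions below.

\begin{prop}\label{upper}
There is an absolute constant $C$ such that, for the modified rule, $\rho\ge Cr/d$ implies $\phi(p,q)\ge\rho/8$ for all $p>0$.
\end{prop}

The hypothesis forces $d\ge C$, so we may assume that $d$ is large. Put $D=\lfloor d/2\rfloor$, $k=\lfloor d/20\rfloor$ and $H=\{0,1\}^{10k}$. We use only the sites of $\Z^D\times H\subseteq\Z^d$, and treat each \df{block} $\{x\}\times H$ as one site of a model on $\Z^D$ with threshold $D-1$.

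With addition in $H$ taken modulo $2$, divide the coordinate vectors of $H$ into sets $G_1,\dots,G_{10}$ of size $k$. Let $\Gamma_1=G_1+\dots+G_5$ and $\Gamma_2=G_6+\dots+G_{10}$. A \df{patch} is a translate of $\Gamma_1$ or $\Gamma_2$. It has $\nu=k^5$ elements, and there are at most $2^d$ patches.

\begin{lemma}\label{tree}
Let $S\subseteq H$ contain at least $2^{-9}\nu$ elements of every patch. Let the vertices of $H$ be independently open with probability $\rho$, where $k\rho\ge2^{18}r$. Let $F$ be the final occupied set for threshold $r$ on the cube $H$, started from the open vertices of $S$. Then for each patch $P$,
\[
\P\bigl(|F\cap P|<\rho\nu/4\bigr)\le e^{-\rho\nu/16}.
\]
\end{lemma}

\begin{proof}
By symmetry let $P$ be a translate of $\Gamma_1$. For $h\in P$, the sets $h+G_6+\dots+G_{5+i}$, $0\le i\le5$, are the generations of a $k$-ary tree in $H$ with root $h$. Its leaves form the patch $h+\Gamma_2$. The trees with different roots in $P$ are disjoint.

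Call a leaf \emph{active} if it is open and in $S$, and any other vertex active if it is open and has at least $r$ active children. Active vertices lie in $F$. Call a vertex at height $j$ above the leaves \emph{heavy} if a fraction at least $2^{j-14}$ of the leaves below it lie in $S$. The root is heavy, heavy leaves lie in $S$, and every other heavy vertex has at least $2^{-14}k$ heavy children.

We claim that each heavy vertex is active with probability at least $\rho/2$. This is clear for leaves. For other heavy vertices, by induction on the height, the number of active children dominates a binomial variable of mean at least $2^{-15}k\rho\ge8r$. By Chebyshev's inequality it is at least $r$ with probability at least $1/2$, and the claim follows. So $|F\cap P|$ dominates a $\operatorname{Bin}(\nu,\rho/2)$ variable, and we finish with Chernoff's bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
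Condition on the seeds, and call $x\in\Z^D$ a \emph{source} if its block consists entirely of seeds. We examine sites of a large finite box $\Lambda\subseteq\Z^D$ one at a time, and declare some of them \emph{successful}. A site not yet examined is \emph{eligible} if it is a source or has successful neighbors in at least $D-1$ directions. We always examine the first eligible site in a fixed order, and stop when there is none.

To examine $x$, first define $S\subseteq H$. If $x$ is a source, let $S=H$. Otherwise choose $D-1$ successful neighbors $y$ in distinct directions, and let $S$ consist of the vertices lying in at least $r$ of their sets $F_y$, which have already been constructed. Now reveal the closed sites in the block of $x$, and let $F_x$ be the set $F$ of Lemma~\ref{tree}. By induction, all of $\{x\}\times F_x$ is eventually occupied in $\Z^d$. For $x$ to be successful we require that, for every patch $P$,
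\begin{enumerate}[(a)]
\item $\rho\nu/4\le|F_x\cap P|\le2\rho\nu$;
\item $|F_x\cap F_y\cap P|\le4\rho^2\nu$ for each previously successful $y$ with $\|x-y\|_1=2$.
\end{enumerate}

We check the hypothesis of Lemma~\ref{tree} when $x$ is not a source. Let $\xi$ be the number of chosen sets $F_y$ that contain a uniformly random element of $P$. Put $\mu=(D-1)\rho$, so that $\mu\ge8r$ if $C$ is large. By (a) and (b) for the chosen neighbors, $\E\xi\ge\mu/4$ and $\E\xi^2\le2\mu+4\mu^2\le5\mu^2$. The Paley--Zygmund inequality gives $\P(\xi\ge r)\ge\P(\xi\ge\E\xi/2)\ge1/320>2^{-9}$, as required.

The lemma controls the lower bound in (a). The upper bounds in (a) and (b) are controlled by Chernoff's bound, since $F_x$ consists of open vertices and $|F_y\cap P|\le2\rho\nu$. There are $2D^2$ possible sites $y$ in (b). So, given the past, the requirements fail with probability at most
\[
2^d(2+2D^2)\exp(-\rho^2\nu/16).
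\]
Since $\rho^2\nu\ge d^{-2}\lfloor d/20\rfloor^5$ is of order at least $d^3$, this is less than $q_0(D)$ for large $d$, by \eqref{quant}. Using extra randomness to reject some further sites, we arrange that each examined site is successful with conditional probability exactly $1-q_0(D)$.

Consider now the modified model on $\Lambda$ with threshold $D-1$, with closed density $q_0(D)$ and with the sources as seeds. Its final occupied set is produced by the same exploration, with ``successful'' read as ``open''. It therefore has the same law as the set of successful sites. The sources are independent with positive density. By \eqref{quant}, the probability that $0$ is successful has a limit of at least $1/2$ as $\Lambda\uparrow\Z^D$. On that event, averaging (a) over the translates of $\Gamma_1$ gives $|F_0|\ge\rho|H|/4$. Translation invariance yields $\phi\ge\rho/8$.
\end{proof}

\begin{prop}
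There is an absolute constant $c>0$ such that, for the standard rule, $\rho\le cr/d$ implies $\phi^+(q)=0$.
\end{prop}

\begin{proof}
Call a site \emph{rich} if it is open and has at least $r$ open neighbors. Let $V$ consist of the rich sites and their open neighbors. If the origin becomes occupied at a positive time, then by tracing occupation backward we find a seed in its component in $V$. By dominated convergence, it suffices to show that this component is almost surely finite. Take $c=2^{-16}/e$. If $r\le5$ then $2d\rho<1$, so the open sites do not percolate. Assume that $r\ge6$, and let $s=\lceil r/2\rceil\le r-3$.

If the component is infinite, then for each $n$ it contains a path $0=x_0,\dots,x_{5n}$ that is a geodesic in $V$. For $1\le i\le n$ choose a rich site $y_i$ equal or adjacent to $x_{5i}$, and let $N_i$ consist of $y_i$ and its open neighbors. The sets $N_i$ are disjoint, and each contains at most three sites of the geodesic. So $y_i$ has $s$ open neighbors off the geodesic. If $y_i$ is itself on the geodesic, it is one of $x_{5i-1},x_{5i},x_{5i+1}$. The expected number of such arrangements of open sites is at most
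\[
\Bigl[(2d\rho)^5(3+2d\rho)\binom{2d}s\rho^s\Bigr]^n\le\bigl[r^6(4ec)^{r/2}\bigr]^n\le2^{-rn},
\]
which tends to $0$.
\end{proof}

\section{The occupation time}\label{s-time}

We now prove Theorem~\ref{time}. Put $m=d-r+1\ge2$. Its lower bound is known when $q=0$: as $p\to0$, with high probability $T\ge\exp^{(r-1)}((\lambda-o(1))p^{-1/m})$. This is due to \cite{BBDM}, and is stated in this form in \cite[Section 1.1]{HMT}. Closed sites can only delay occupation, so the same bound holds for all $q$. We will also use that $g$ is decreasing and $\lambda$ is finite \cite{BBM,BBDM}.

For the upper bound we may assume that the seeds have density exactly $p$. Fix $\eta\in(0,1/8)$. Choose $K\ge1000$ so large that $\delta=800/K$ satisfies $(1-\delta)^{-1/m}<1+\eta$, and define $a$ and $M$ from this $K$ as in \eqref{const}.

Under the standard rule, a layer is also helped by the seeds just beyond it. To take this into account we alter the dynamics on a box. For $0\le s\le r$, consider $\Z^j$ with $j=d-r+s$, and the parameters $(j,s,9^{r-s}a)$. In addition to the seeds $A$, take an independent set $A'$ of \df{primed} sites with density $1-(1-p)^{r-s}$. In the \df{assisted dynamics} on $B$ with obstacles $X$, all seeds are occupied from the start, including those in $X\cup B^c$. Only the sites of $B\setminus X$ are updated. Such a site becomes occupied once it has $s$ occupied neighbors, or $s-1$ if it is primed. We redefine $U_s(B,X)$, and hence the word filled, using these dynamics.

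For a layer $F=(B+e)\setminus B$ we use the assisted dynamics in its hyperplane, with threshold $s-1$ and primed set $A'\cup(A-e)$. Within that hyperplane this set is independent of the seeds, and has the density prescribed for threshold $s-1$.

Lemmas~\ref{repair}, \ref{extend} and~\ref{droplet} hold with the same proofs. Indeed, a site of $U_s(B,X)\setminus X$ still has at most $j-2$ occupied neighbors, and a site $x\in F$ that is primed only for the layer has the additional occupied neighbor $x+e$. The event that $B$ is filled is increasing in $(A,A')$ and depends only on sites within distance $1$ of $B$. So the inductive step in the proof of Proposition~\ref{growth}, with the conclusion \eqref{recur}, remains valid too.

With threshold $s=1$ the dimension is $m$ and all layers are filled. By Lemma~\ref{droplet}, a box is then filled as soon as it has a safe site that is a seed or is primed. For an $n$-box with $n$-small obstacles, this gives
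\begin{equation}\label{one}
\P(\text{the box is not filled})\le\exp(-pn^m/2).
\end{equation}
The constant $\lambda$ appears at the next threshold.

\begin{lemma}\label{two}
For the assisted dynamics with threshold $2$ and all small $p$, the bounds \eqref{scale} hold with $L=L_2:=\exp\bigl((1+4\eta)\lambda p^{-1/m}\bigr)$ and some $\gamma>0$ that does not depend on $p$.
\end{lemma}

\begin{proof}
Here $j=m+1$. By Lemma~\ref{droplet}, \eqref{one} and Harris's inequality, $R$ is filled with probability at least
\[
p\prod_{t\ge1}\bigl(1-e^{-p(t/3)^m/2}\bigr)^{2j}\ge\exp(-Cp^{-1/m}),
\]
as we see by comparing the logarithm of the product with an integral. This gives the first case of \eqref{scale}.

Let $n\ge L_2$ and $w=\lceil n^\eta\rceil$. Call $z$ \emph{central} if it is safe and $z+Q_{w+1}\subseteq R$. By \eqref{safe}, at least half of $R$ is central when $p$ is small. Fix a central $z$ and a direction $e=\pm e_i$, and let $F_t$ be the layer of $z$ in direction $e$ at stage $t$.

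For $3\le t\le w+1$, consider the $m$-dimensional cube in $F_t$ with center $z+te$ and side $2t-3$. Its translate by $-e$ lies in $F_{t-1}$. By \eqref{safe}, applied to both layers, the cube contains a set $\Sigma_t$ of exactly $\sigma_t=\lceil(1-\delta)(2t-3)^m\rceil$ sites $x$ such that $x$ is safe for $F_t$ and $x-e$ is safe for $F_{t-1}$. Let $I_t$ be the event that $\Sigma_t$ meets $A$, and $I_t'$ the event that it meets $A'$. These events are all independent, and $F_t$ is filled on $I_t\cup I_t'\cup I_{t+1}$.

Put $u_t=1-(1-p)^{\sigma_t}$ and $v_t=(1-u_t)^{r-1}$, so that $I_t$ has probability $u_t$ and $I_t\cup I'_t$ has probability $1-v_t$. Let $\alpha_t$ be the probability that $I_i\cup I_i'\cup I_{i+1}$ occurs for all $i\in[t,w]$. Then $\alpha_{w+1}=\alpha_{w+2}=1$ and
\[
\alpha_t=(1-v_t)\alpha_{t+1}+v_tu_{t+1}\alpha_{t+2}.
\]
Dividing \eqref{beta} by $u^2$ gives a quadratic equation $y^2=c_1y+c_2$ for $y=\beta(u)/u$, with $c_1,c_2\ge0$ nonincreasing in $u$. So $u/\beta(u)$ is nondecreasing, and
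\[
1-v_t+v_t\frac{u_{t+1}}{\beta(u_{t+1})}\ge1-v_t+v_t\frac{u_t}{\beta(u_t)}=\beta(u_t).
\]
Downward induction now gives $\alpha_t\ge\prod_{i\ge t}\beta(u_i)$. Hence
\begin{equation}\label{nogap}
-\log\alpha_3\le\sum_{t\ge3}g\bigl((1-\delta)p(2t-3)^m\bigr)\le\tfrac12\lambda\bigl((1-\delta)p\bigr)^{-1/m}.
\end{equation}

Require in addition that $z+Q_2\subseteq A$, and combine the $2j$ directions by Harris's inequality. By Lemma~\ref{droplet}, for small $p$ the cube $z+Q_w$ is filled with probability at least
\[
\theta:=\exp\bigl(-j(1+\eta)\lambda p^{-1/m}\bigr)\ge n^{-j(1-2\eta)}.
\]
There are $J\ge\frac12(n/7w)^j$ central sites at mutual distances greater than $3w$, so $\theta J\ge cn^{j\eta}$ for some $c=c(j)>0$. By \eqref{one}, a layer at a stage after $w$ fails to be filled with probability at most $e^{-w}$. As in \eqref{boost}, the probability that $R$ is not filled is at most
\[
e^{-\theta J}+6jn(3n)^je^{-w}\le\exp(-n^{\eta/2}).\qedhere
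\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{time}]
By Lemma~\ref{two} and \eqref{recur}, the bounds \eqref{scale} hold for each threshold $s\in[3,r]$ with $L_s=\exp(CL_{s-1}\log L_{s-1})$, where $C$ and $\gamma$ do not depend on $p$. Put $n=\lceil L_r\rceil$ and $w=\lceil n^\eta\rceil$.

Let $Y$ be the closed set, graded as in Lemma~\ref{random}, and let $X=Y^4\cap Q_n$, which is $a$-sparse. Every site of $Q_n\setminus X$ is open and has only open neighbors, and for $s=r$ no site is primed. So any site of $Q_n\setminus X$ occupied by the assisted dynamics on a box $B\subseteq Q_n$ is occupied no later in the true dynamics. The assisted dynamics on $B$ stop changing after at most $|B|$ steps.

Let $E$ be the event that $\dist(0,Y_k)>2(M\ell_k)^{1/\eta}$ for all $k$. Since $\ell_k\le M^{2^k}$, Lemma~\ref{random} gives $\P(E^c)\le\sum_k(C'q)^{2^k}$ with $C'=C'(d,\eta)$, and this tends to $0$ with $q$. On $E$ we have $0\notin X^{2a}$, and $X_k\ne\emptyset$ implies $M\ell_k\le w$. Thus $X$ is $w$-small. We condition on a closed set for which $E$ occurs.

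If $r\ge3$, then $Q_n$ is filled with high probability, in which case $T\le|Q_n|$. This gives
\[
T\le\exp^{(r-1)}\bigl((1+4\eta+o(1))\lambda p^{-1/m}\bigr).
\]

If $r=2$ we need a better bound on the speed of growth. By the proof of Lemma~\ref{two}, with high probability some translate $z+Q_w\subseteq Q_n$ is filled. By \eqref{one} and a union bound, with high probability so is every layer on every translate of $Q_w$ in $Q_n$. Move the cube $z+Q_w$ to $Q_w$, inside $Q_n$, by at most $dn$ unit translations. Suppose that $B$ is the current cube and that $B\setminus X^{2a}$ is occupied at some time. Let $F$ be the layer on $B$ in the direction of the next translation. Apply Lemma~\ref{extend} with $\tau=w$, and with $B\setminus X^{2a}$ added to the seeds. It shows that $(B\cup F)\setminus X^{2a}$ is occupied at most $(2w+2)^d$ steps later. Hence
\[
T\le(dn+1)(2w+2)^d\le\exp\bigl((1+d\eta+o(1))(1+4\eta)\lambda p^{-1/m}\bigr).
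\]
As $\eta$ is arbitrary, the theorem follows in both cases.
\end{proof}

\section{Open Problems}\label{s-open}

\begin{enumerate}[(i)]
\item For fixed $r\ge2$, does $d\,(1-q_c(d,r))$ converge as $d\to\infty$, and to what?
\item Fix a small $q>0$ and condition on $T<\infty$. Does the analog of Theorem~\ref{time} hold as $p\to0$, with a constant $\lambda(d,r,q)$?
\item For the standard rule with $d=r\ge3$, can the logarithm be removed from Corollary~\ref{diag}? For the modified rule with $d=r=2$ it cannot be removed entirely \cite{GHLS}.
\item Our results say nothing about the continuity of $\phi^+$ at $q_c$, raised in \cite{GH}. Is there a jump when $r\ge2$ and $d$ is large?
\end{enumerate}

\end{document}
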